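\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}

\title{Clifford-Klein forms of finite volume and regular subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find an obstruction to Clifford-Klein forms $\Gamma\backslash G/H$ of finite volume. It applies to all reductive homogeneous spaces of simple Lie groups, and it requires neither compactness of the form nor any hypothesis on the discontinuous group $\Gamma$. We deduce that if $\fh$ is a regular subalgebra of $\fg$, then $G/H$ has a form of finite volume only when $H$ is compact or $H=G$. In particular, $SL(n,\mathbb{K})/SL(m,\mathbb{K})$ has no such form for $n>m\geq 2$ and $\mathbb{K}=\mathbb{R},\mathbb{C},\mathbb{H}$. We also exclude several families of symmetric spaces, and show that standard forms of finite volume come from Lie algebra decompositions.
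\end{abstract}

\section{Introduction}
\subsection{The problem}
Let $G$ be a connected non-compact linear Lie group with simple Lie algebra $\fg$, and let $H\subset G$ be a closed connected reductive subgroup. The space $G/H$ carries a $G$-invariant measure.

\begin{definition}
{\rm A {\it Clifford-Klein form} of $G/H$ is a quotient $M=\Gamma\backslash G/H$ by a discrete subgroup $\Gamma\subset G$ acting properly on $G/H$. It has {\it finite volume} if the induced measure on $M$ is finite. It is {\it standard} if $\Gamma$ lies in a reductive subgroup $L$ which acts properly on $G/H$.}
\end{definition}

For non-compact $H\neq G$, all spaces known to have compact forms come from decompositions $\fg=\fh+\fl$ with $\fh\cap\fl$ compact. These were classified by Onishchik \cite{on} and are listed in Table 1 of \cite{bt1}. Every lattice in $L$ then gives a form of finite volume. Kobayashi's conjecture predicts that no other space has a compact form.

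Boche\'nski and Tralle \cite{bt1,bt2} attacked the standard case by means of root decompositions. They excluded standard compact forms when $\fh$ lies in a regular subalgebra of smaller real rank, and asked whether every standard triple $(\fg,\fh,\fl)$ is a decomposition. For general compact forms there are obstructions of many kinds, see \cite{kob,kob-d,bela,z,lz,mar,sh,kt,kmt}. The other half of the existence problem is much less understood.

\begin{question}\label{q}
Which homogeneous spaces $G/H$ admit Clifford-Klein forms of finite volume?
\end{question}

The Calabi-Markus phenomenon \cite{kob} and Benoist's theorem \cite{ben} restrict $\Gamma$ itself, and so do not depend on compactness. The topological obstructions, however, rely on the fundamental class of $M$ or on the cohomological dimension of $\Gamma$, and the sharpness theorem of \cite{kt} relies on co-compactness. None of these is available for Question \ref{q}. When $H$ is non-compact, there is no known description of the ends of a form of finite volume, and we do not even know that $\Gamma$ is finitely generated. Our results make no assumption on the ends.

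\subsection{Results}
Fix a Cartan involution $\theta$ preserving $H$, with Cartan decomposition $\fg=\mathfrak{k}+\fp$ and maximal compact subgroup $K$. Let $\|g\|$ be the distance from $K$ to $gK$ in $G/K$, and put $B_R=\{g\,|\,\|g\|\leq R\}$. Call a probability measure on $G$ {\it admissible} if it is compactly supported, $K$-bi-invariant and invariant under inversion.

The first theorem says that a form of finite volume cannot lose all the mass of a spherical average in its ends.

\begin{theorem}\label{thm:return}
If $\Gamma\backslash G/H$ has finite volume, then there is $c>0$ such that
$$(\nu*\nu)(\Gamma B_2H)\geq c$$
for every admissible measure $\nu$.
\end{theorem}

As in \cite{bt1}, we say that $\fh$ is {\it regular} if it is normalized by a maximal abelian subspace $\fa\subset\fp$. Our main result answers Question \ref{q} for this class.

\begin{theorem}\label{thm:regular}
Let $\fh$ be a regular subalgebra of $\fg$. Then $G/H$ admits a Clifford-Klein form of finite volume if and only if $H$ is compact or $H=G$.
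\end{theorem}

Let $\fa_h$ be a maximal abelian subspace of $\fh\cap\fp$. For $\chi\in\fa_h$, denote by $r_H(\chi)$ the sum of the positive eigenvalues of $\operatorname{ad}\chi$ on $\fh$, counted with multiplicities (compare \cite{bk}). The next theorem is a finite volume counterpart of Kobayashi's comparison theorem \cite{kob-d}.

\begin{theorem}\label{thm:compare}
Let $H$ and $H'$ be non-compact, closed, connected, $\theta$-stable subgroups with $\fa_h=\fa_{h'}$. If $r_H(\chi)<r_{H'}(\chi)$ for all non-zero $\chi\in\fa_h$, then $G/H$ admits no Clifford-Klein form of finite volume.
\end{theorem}

The last theorem answers the question of \cite{bt1} on decompositions, for finite volume as well as for compact forms.

\begin{theorem}\label{thm:standard}
Let $H$ and $L$ be identity components of reductive algebraic subgroups of $G$, for example connected semisimple subgroups. If a discrete subgroup $\Gamma\subset L$ gives a Clifford-Klein form of $G/H$ of finite volume, then $\fg=\fh+\fl$.
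\end{theorem}

Theorem \ref{thm:return} rests on Gelfand's lemma that $K$-bi-invariant measures commute. The lemma turns a return probability into a square norm on $M$, which finite volume bounds from below. Theorem \ref{thm:regular} plays this bound against a packing inequality for $\Gamma$. The packing argument resembles the code-anticode bound of Delsarte \cite{del}, and the idea of integrating matrix coefficients over $H$ is due to Margulis \cite{mar}.

We do not settle Question \ref{q} in general. In particular, Theorem \ref{thm:regular} does not cover every subalgebra of a regular subalgebra, and we obtain nothing new for pseudo-Riemannian hyperbolic spaces.

\section{Preliminaries}
\subsection{The Cartan projection}
Let $\fa\subset\fp$ be maximal abelian, with $\fa_h\subset\fa$. We identify $\fa$ and $\fa^*$ by the Killing form. Let $\Sigma$ be the restricted root system, $m_\alpha$ the multiplicities, $W$ the Weyl group and $\fa^+$ a closed chamber. Put $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$. The dominant $W$-conjugate of $x\in\fa$ is denoted by $x^+$. Recall that $|x^+-y^+|\leq|x-y|$ and $\langle x^+,y^+\rangle=\max_{w\in W}\langle x,wy\rangle$.

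The Cartan projection $\mu:G\to\fa^+$ is defined by $g\in Ke^{\mu(g)}K$, so that $\|g\|=|\mu(g)|$. We write $\one_R$ for the indicator function of $B_R$. Haar measure on $K$ has mass one. The notation $\lesssim$ hides a constant which may depend on $G$, the subgroups under consideration and the radii $R,r$, but on nothing else.

Let $\fa_h^+$ be a closed chamber of $H$, with Cartan projection $\mu_H$. Then $\mu(h)=\mu_H(h)^+$. The integration formula in polar coordinates (\cite{hel}, Chapter I, \S5) shows that the image of Haar measure of $H$ under $\mu_H$ has density $\lesssim e^{r_H(\chi)}$. It also gives, for $u\in\fa^+$ and $\chi\in\fa_h^+$,
\begin{equation}\label{eq:vol}
\vol\{g\,|\,|\mu(g)-u|\leq R\}\asymp e^{2\rho(u)},\qquad
\vol_H\{h\,|\,|\mu_H(h)-\chi|\leq R\}\asymp e^{r_H(\chi)}.
\end{equation}

The following fact is well known.

\begin{lemma}\label{lem:convex}
For $g,h\in G$, the vector $\mu(hg)-\mu(h)$ lies in the convex hull of $W\mu(g)$. Both $|\mu(hg)-\mu(h)|$ and $|\mu(gh)-\mu(h)|$ are at most $\|g\|$.
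\end{lemma}
\begin{proof}
We may take $g=\exp Y$ with $Y\in\fp$. By continuity we may assume that $\mu(h)$ is regular. Then $\mu(h\exp tY)$ is regular for all but finitely many $t\in[0,1]$. At a regular point $h\exp tY=k_1e^xk_2$, its derivative is the orthogonal projection of $\operatorname{Ad}(k_2)Y$ onto $\fa$. By Kostant's theorem \cite{kos}, this projection lies in the convex hull of $W\mu(g)$. Integration gives the first claim and the first inequality. The second inequality follows by taking inverses.
\end{proof}

For $x,y\in G$ put
$$\beta_R(x,y)=\int_K\one_R(xky^{-1})\,dk.$$
For every $K$-bi-invariant positive measure $\omega$ we have
\begin{equation}\label{eq:beta}
(\one_R*\omega)(x)=\int\beta_R(x,y)\,d\omega(y).
\end{equation}

\begin{lemma}\label{lem:beta}
Let $u=\mu(x)$.
\begin{enumerate}
\item $\beta_R(x,y)\lesssim e^{-2\rho(u)}$, and $\beta_R(x,y)=0$ unless $|\mu(y)-u|\leq R$.
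\item If $|\mu(y)-u|\leq r$, then $\beta_{r+2}(x,y)\gtrsim e^{-2\rho(u)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vanishing follows from Lemma \ref{lem:convex}. The number $\beta_R(x,y)$ depends only on $\mu(x)$ and $\mu(y)$. Taking $x,x'\in\exp\fa^+$, we see that $\beta_R(x,y)\leq\beta_{R+s}(x',y)$ whenever $|\mu(x)-\mu(x')|\leq s$. Moreover, $\int_G\beta_R(x',y)\,dx'=\vol B_R$.

For 1), integrate $\beta_R(x,y)\leq\beta_{R+1}(x',y)$ over $|\mu(x')-u|\leq1$. For 2), integrate $\beta_1(x',y)\leq\beta_{r+2}(x,y)$ over $|\mu(x')-\mu(y)|\leq1$, a set which contains the support of the left side. In both cases apply (\ref{eq:vol}).
\end{proof}

\subsection{Spherical functions}
Convolution of compactly supported $K$-bi-invariant measures is commutative. By monotone convergence, this remains true for positive measures when one factor has non-compact support.

For $\xi\in\fa$, let $\varphi_\xi>0$ be the spherical function with real parameter $\xi$, with the convention $\varphi_\rho=1$. We use the following facts (\cite{hel}, Chapter IV). The function $\varphi_\xi$ depends only on $W\xi$, equals $1$ at the identity, and is an eigenfunction of the Laplacian of $G/K$ with eigenvalue $|\xi|^2-|\rho|^2$. It satisfies
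\begin{equation}\label{eq:product}
\int_K\varphi_\xi(hkg)\,dk=\varphi_\xi(h)\varphi_\xi(g).
\end{equation}
Restricting Harish-Chandra's integral for $\varphi_{\xi^+}$ to a small neighbourhood of the identity in $K$ gives
\begin{equation}\label{eq:lower}
\varphi_\xi(e^v)\geq c_\xi\,e^{\langle\xi^+-\rho,\,v\rangle},\qquad v\in\fa^+,
\end{equation}
with $c_\xi>0$. Finally, by Anker's estimate \cite{an},
\begin{equation}\label{eq:anker}
\varphi_0(e^v)\asymp P(v)e^{-\rho(v)},\qquad P(v)=\prod(1+\alpha(v)),\qquad v\in\fa^+,
\end{equation}
where the product runs over the positive indivisible roots.

\begin{lemma}\label{lem:prob}
There is $N$ such that for all $g,h\in G$ and $u\in\fa^+$, the set
$$\{k\in K\,|\,|\mu(hkg)-u|\leq R\}$$
has measure $\lesssim(1+\|g\|)^N\,e^{\rho(u)-\rho(\mu(h))-\rho(\mu(g))}$.
\end{lemma}
\begin{proof}
On this set $\varphi_0(hkg)\gtrsim P(u)e^{-\rho(u)}$. By (\ref{eq:product}) and (\ref{eq:anker}), its measure is therefore
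$$\lesssim\frac{P(\mu(h))P(\mu(g))}{P(u)}\,e^{\rho(u)-\rho(\mu(h))-\rho(\mu(g))}.$$
If the set is non-empty, then $|\mu(h)-u|\leq R+\|g\|$. So the fraction is bounded by a polynomial in $\|g\|$.
\end{proof}

\subsection{Proper actions and the counting function}
Let $\Gamma$ act properly on $G/H$. We normalize the measures so that $dg=dh\,d(gH)$ and
$$\int_M\sum_{\gamma\in\Gamma}\psi(\gamma x)\,dx=\int_{G/H}\psi .$$
Regard Haar measure $m_H$ of $H$ as a measure on $G$, and put $m=m_K*m_H*m_K$. Define the counting function
$$n_R(g)=\sum_{\gamma\in\Gamma}\int_H\one_R(\gamma gh)\,dh.$$
It vanishes outside $\Gamma B_RH$. Since $H$ is unimodular, every admissible $\nu$ satisfies
\begin{equation}\label{eq:count}
\int n_R\,d\nu=\sum_{\gamma\in\Gamma}(\one_R*m*\nu)(\gamma).
\end{equation}

\begin{lemma}\label{lem:bounded}
The function $n_R$ is bounded on $G$.
\end{lemma}
\begin{proof}
By properness, $F=\{\gamma\,|\,\gamma B_RH\cap B_RH\neq\emptyset\}$ is finite. For a given $g$, at most $|F|$ elements $\gamma$ satisfy $\gamma g\in B_RH$. Each of them contributes at most $\vol_H(H\cap B_{2R})$.
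\end{proof}

Let $\kappa=\kappa_\varepsilon$ be normalized Haar measure on $B_\varepsilon$, and let $\kappa^n$ be its $n$-th convolution power. These measures are admissible. Put $F_R(g)=\sum_\gamma\one_R(\gamma g)$, a function in $L^2(\Gamma\backslash G)$.

\begin{lemma}\label{lem:escape}
If $H$ is non-compact, then, as $n\to\infty$,
$$\|F_R*\kappa^n\|_{L^2(\Gamma\backslash G)}\to0,\qquad\sum_{\gamma\in\Gamma}(\one_R*\kappa^n)(\gamma)\to0.$$
\end{lemma}
\begin{proof}
The group $H$ acts properly on $\Gamma\backslash G$. By Poincar\'e recurrence, $\Gamma\backslash G$ has infinite volume, so $L^2(\Gamma\backslash G)$ has no non-zero invariant vector. The operator $T:F\mapsto F*\kappa$ is a self-adjoint contraction. A vector fixed by $T^2$ is fixed by the support of $\kappa^2$, which generates $G$. Hence $T^n\to0$ strongly, and this is the first claim. Since $\vol(B_1)\one_R\leq\one_{R+1}*\one_1$, the sum in the second claim is at most $\langle T^nF_{R+1},F_1\rangle/\vol(B_1)$.
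\end{proof}

\section{Proof of Theorem \ref{thm:return}}
Let $\nu$ be admissible and put $\phi=\one_1*\nu$. This function is $K$-bi-invariant and, by commutativity, invariant under inversion. Define
$$\psi(gH)=\int_H\phi(gh)\,dh,\qquad\Psi(x)=\sum_{\gamma\in\Gamma}\psi(\gamma x).$$
Then $\Psi$ is a non-negative function on $M$, and $\int_M\Psi=\int_G\phi=\vol B_1$. Unfolding gives
\begin{equation}\label{eq:square}
\int_M\Psi^2=\sum_{\gamma\in\Gamma}\int_G\int_H\phi(\gamma gh)\phi(g)\,dh\,dg=\sum_{\gamma\in\Gamma}(\phi*m_H*\phi)(\gamma).
\end{equation}
Because $\phi$ is $K$-bi-invariant, we may replace $m_H$ by $m$. All factors then commute, so
$$\phi*m*\phi=\one_1*\one_1*m*\nu*\nu\leq\vol(B_1)\,\one_2*m*\nu*\nu.$$
The measure $\nu*\nu$ is admissible. By the Cauchy-Schwarz inequality and (\ref{eq:count}),
\begin{equation}\label{eq:key}
\frac{(\vol B_1)^2}{\vol M}\leq\int_M\Psi^2\leq\vol(B_1)\int n_2\,d(\nu*\nu).
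\end{equation}
The function $n_2$ is bounded and vanishes outside $\Gamma B_2H$. The theorem follows. \hfill$\square$

\section{Proof of Theorem \ref{thm:regular}}
If $H$ is compact, any lattice of $G$ gives a form of finite volume. If $H=G$, the space is a point. From now on $H$ is non-compact, $H\neq G$, the subspace $\fa$ normalizes $\fh$, and $\Gamma$ acts properly on $G/H$. We must show that $\vol M=\infty$.

\subsection{The roots of a regular subalgebra}
The algebra $\fh$ is the sum of its $\fa$-weight spaces. Put
$$d_\alpha=\dim(\fh\cap\fg_\alpha),\qquad\Sigma_h=\{\alpha\in\Sigma\,|\,d_\alpha>0\},\qquad\fa_h=\fa\cap\fh.$$
Let $\fz$ be the orthogonal complement of $\fa_h$ in $\fa$, and $\pr:\fa\to\fz$ the projection.

For non-zero $X\in\fh\cap\fg_\alpha$, the bracket $[X,\theta X]\in\fh$ is a non-zero multiple of $\alpha$. Thus $\Sigma_h\subset\fa_h$. It follows that $\fz$ centralizes $H$, that $\fa_h$ is maximal abelian in $\fh\cap\fp$, and that $\Sigma_h$ is the restricted root system of $\fh$. The Weyl group of $H$ is a subgroup of $W$ which fixes $\fz$ pointwise.

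Choose positive roots $\Sigma_h^+$ and put
$$\lambda=\sum_{\alpha\in\Sigma_h^+}d_\alpha\alpha\in\fa_h.$$
Then $r_H=\lambda$ on $\fa_h^+$. We choose the chamber $\fa^+$ so that it contains $\lambda$. Since $\langle\lambda,\alpha\rangle>0$ on $\Sigma_h^+$, these roots are positive in $\Sigma$. Finally, set
$$\eta=\rho-\lambda.$$

\begin{lemma}\label{lem:short}
If $\Sigma_h\neq\emptyset$, then $|\eta|<|\rho|$.
\end{lemma}
\begin{proof}
We have
$$|\rho|^2-|\eta|^2=2\langle\rho,\lambda\rangle-|\lambda|^2=\sum_{\alpha>0}(m_\alpha-d_\alpha)\langle\alpha,\lambda\rangle,$$
and all terms are non-negative. If the sum vanishes, then $\fh$ contains every $\fg_\alpha$ with $\langle\alpha,\lambda\rangle\neq0$. The subalgebra generated by these spaces is normalized by the centralizer of $\lambda$, so it is an ideal of $\fg$. It is non-zero because $\lambda\neq0$. As $\fg$ is simple, we get $\fh=\fg$, a contradiction.
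\end{proof}

For $\chi\in\fa_h$ define
$$\Delta(\chi)=\lambda(\chi^+)-\lambda(\chi)\geq0.$$

\begin{lemma}\label{lem:position}
There is $C_0\geq1$ with the following property. For all $\chi\in\fa_h$ and $u\in\fa^+$ there is $x\in Wu$ such that
$$\lambda(x)=\lambda(u),\qquad|\pr x|\leq|u-\chi^+|+C_0\Delta(\chi).$$
\end{lemma}
\begin{proof}
The zero set of $\Delta$ in $\fa_h$ is the polyhedral cone given by the inequalities $\lambda(w\chi)\leq\lambda(\chi)$, $w\in W$. The number $\Delta(\chi)$ is the largest violation of these inequalities. By Hoffman's bound \cite{hof}, there is $\chi_0\in\fa_h$ with $\Delta(\chi_0)=0$ and $|\chi-\chi_0|\leq C_0\Delta(\chi)$.

Choose $w$ in the stabilizer of $\lambda$ such that $\alpha(w^{-1}\chi_0)\geq0$ for all simple roots $\alpha\perp\lambda$. The same inequality holds for the other simple roots, since otherwise a simple reflection would increase the value of $\lambda$. Hence $\chi_0=w\chi_0^+$. Put $x=wu$. Then $\lambda(x)=\lambda(u)$, and
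$$|\pr x|\leq|x-\chi_0|=|u-\chi_0^+|\leq|u-\chi^+|+|\chi-\chi_0|.\qedhere$$
\end{proof}

\subsection{A packing inequality}
For $z\in\fz$ and $\gamma\in\Gamma$ put
$$w_z(\gamma)=\max\{e^{\lambda(x)-2\rho(\mu(\gamma))}\,|\,x\in W\mu(\gamma),\ |\pr x-z|\leq1\},$$
with $w_z(\gamma)=0$ if there is no such $x$.

\begin{lemma}\label{lem:packing}
We have $\sum_{\gamma\in\Gamma}w_z(\gamma)\lesssim1$, uniformly in $z\in\fz$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:bounded},
$$\sum_{\gamma\in\Gamma}\int_H\beta_4(\gamma,he^z)\,dh=\int_Kn_4(ke^{-z})\,dk\lesssim1.$$
Let $x$ realize $w_z(\gamma)$, and let $\chi\in\fa_h^+$ be conjugate to $x-\pr x$ under the Weyl group of $H$. Then $\lambda(\chi)\geq\lambda(x)$ and $\mu(\gamma)=(\chi+\pr x)^+$.

Since $e^z$ centralizes $H$, we have $\mu(he^z)=(\mu_H(h)+z)^+$. So every $h$ with $|\mu_H(h)-\chi|\leq1$ satisfies $|\mu(he^z)-\mu(\gamma)|\leq2$. By (\ref{eq:vol}), these $h$ form a set of volume $\gtrsim e^{\lambda(x)}$. Lemma \ref{lem:beta} now gives $\int_H\beta_4(\gamma,he^z)\,dh\gtrsim w_z(\gamma)$.
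\end{proof}

\begin{proposition}\label{prop:decay}
There is $N$ such that every admissible $\nu$ satisfies
$$\int n_2\,d\nu\lesssim\int(1+\|g\|)^N\varphi_\eta(g)\,d\nu(g).$$
\end{proposition}
\begin{proof}
The exponent $N$ may increase from line to line. By (\ref{eq:count}), (\ref{eq:beta}) and Lemma \ref{lem:beta},
$$\int n_2\,d\nu\lesssim\int\sum_{\gamma\in\Gamma}I(\gamma,g)\,d\nu(g),$$
where, with $u=\mu(\gamma)$,
$$I(\gamma,g)=e^{-2\rho(u)}\int_Hm_K\{k\,|\,|\mu(hkg)-u|\leq2\}\,dh.$$
Fix $g$ and put $v=\mu(g)$. Let $E_\gamma$ be the set of $\chi\in\fa_h^+$ such that $u-\chi^+$ is within distance $2$ of the convex hull of $Wv$. It is compact and has volume $\lesssim(1+|v|)^{\dim\fa}$. By Lemma \ref{lem:convex}, only those $h$ with $\mu_H(h)\in E_\gamma$ contribute to $I(\gamma,g)$. We discard the $\gamma$ for which $E_\gamma$ is empty. Lemma \ref{lem:prob} gives
$$I(\gamma,g)\lesssim(1+|v|)^Ne^{-2\rho(u)-\rho(v)}\int_{E_\gamma}e^{\lambda(\chi)+\rho(u)-\rho(\chi^+)}\,d\chi.$$
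For $\chi\in E_\gamma$ the exponent under the integral satisfies
\begin{align*}
\lambda(\chi)+\rho(u)-\rho(\chi^+)&=\lambda(u)+\langle\eta,u-\chi^+\rangle-\Delta(\chi)\\
&\leq\lambda(u)+\langle\eta^+,v\rangle+2|\eta|-\Delta(\chi).
\end{align*}
Let $\Delta_\gamma$ be the minimum of $\Delta$ on $E_\gamma$. Using (\ref{eq:lower}), we obtain
\begin{equation}\label{eq:I}
I(\gamma,g)\lesssim(1+|v|)^N\varphi_\eta(g)\,e^{-\Delta_\gamma}\,e^{\lambda(u)-2\rho(u)}.
\end{equation}

It remains to sum over $\Gamma$. Let $Z\subset\fz$ be a maximal $1$-separated set. Apply Lemma \ref{lem:position} to a point of $E_\gamma$ where $\Delta=\Delta_\gamma$, and choose $z\in Z$ within distance $1$ of the resulting $\pr x$. Then
$$e^{\lambda(u)-2\rho(u)}\leq w_z(\gamma),\qquad|z|\leq|v|+3+C_0\Delta_\gamma.$$
The second inequality gives $e^{-\Delta_\gamma}\leq\min\{1,e^{(|v|+3-|z|)/C_0}\}$. Therefore, by Lemma \ref{lem:packing},
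$$\sum_{\gamma}e^{-\Delta_\gamma}e^{\lambda(u)-2\rho(u)}\lesssim\sum_{z\in Z}\min\{1,e^{(|v|+3-|z|)/C_0}\}\lesssim(1+|v|)^{\dim\fz}.$$
Together with (\ref{eq:I}), this proves the proposition.
\end{proof}

\subsection{Completion of the proof}
Assume that $\vol M<\infty$.

{\it Case 1: $\Sigma_h\neq\emptyset$.} By Lemma \ref{lem:short}, the Laplacian of $\varphi_\eta$ is negative at the base point of $G/K$. The mean value of $\varphi_\eta$ over a small ball is therefore less than $1$. Fix $\varepsilon$ with $q=\int\varphi_\eta\,d\kappa_\varepsilon<1$. By (\ref{eq:product}), $\int\varphi_\eta\,d\kappa^n=q^n$. As $\kappa^n$ is supported in $B_{n\varepsilon}$, Proposition \ref{prop:decay} yields
$$\int n_2\,d\kappa^{2n}\lesssim(1+2n\varepsilon)^Nq^{2n}\longrightarrow0.$$
This contradicts (\ref{eq:key}) for $\nu=\kappa^n$.

{\it Case 2: $\Sigma_h=\emptyset$.} Here we follow Margulis \cite{mar}. The group $H$ is the product of a compact group and $\exp\fa_h$, with $\fa_h\neq0$. Let $\pi$ be the representation of $G$ on $L^2(\Gamma\backslash G)$. There is $\delta>0$ such that all $K$-invariant vectors $F$ satisfy
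$$|\langle\pi(g)F,F\rangle|\lesssim e^{-\delta\|g\|}\|F\|^2.$$
If $G$ has real rank at least two, this is Cowling's uniform decay theorem \cite{cow}, since $\pi$ has no non-zero invariant vector. If the rank is one, then $KHK=G$, so $\Gamma$ is finite and $\pi\subset L^2(G)$. The matrix coefficient is then bounded by $\varphi_0(g)\|F\|^2$.

Take $\nu=\kappa^n$ and $\Phi=F_1*\kappa^n$. The function $e^{-\delta\|h\|}$ is integrable on $H$. By (\ref{eq:square}) and Lemma \ref{lem:escape},
$$\int_M\Psi^2=\int_H\langle\pi(h)\Phi,\Phi\rangle\,dh\lesssim\|\Phi\|^2\longrightarrow0.$$
This again contradicts (\ref{eq:key}). Theorem \ref{thm:regular} is proved. \hfill$\square$

\section{Proofs of Theorems \ref{thm:compare} and \ref{thm:standard}}
\subsection{Proof of Theorem \ref{thm:compare}}
Let $\Gamma$ act properly on $G/H$. Since $KHK=KH'K$, it also acts properly on $G/H'$. Let $m'$ and $n'_R$ be the measure and the counting function attached to $H'$.

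By continuity and homogeneity, $r_{H'}(\chi)-r_H(\chi)\geq\delta|\chi|$ for some $\delta>0$. Given $u\in\fa^+$, consider the points $\chi\in\fa_h$ with $|\chi^+-u|\leq2$. If there are any, choose one which maximizes $r_H$. Applying (\ref{eq:vol}) to $H$ and $H'$, we find
$$m\{g\,|\,|\mu(g)-u|\leq2\}\lesssim e^{r_H(\chi)}\lesssim e^{-\delta|u|}\,m'\{g\,|\,|\mu(g)-u|\leq3\}.$$
If there are none, the left side is zero. By (\ref{eq:beta}) and Lemma \ref{lem:beta}, for every $\tau>0$ there are $R$ and $C$ such that
$$\one_2*m\leq\tau\,\one_5*m'+C\,\one_R.$$
Convolve with $\kappa^{2n}$ and sum over $\Gamma$. Formula (\ref{eq:count}) and Lemma \ref{lem:escape} give
$$\limsup_{n\to\infty}\int n_2\,d\kappa^{2n}\leq\tau\sup n'_5.$$
The supremum is finite by Lemma \ref{lem:bounded}, and $\tau$ is arbitrary. By (\ref{eq:key}), $\vol M=\infty$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:standard}}
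Let $G^c,H^c,L^c$ be the complex Zariski closures.

\begin{lemma}\label{lem:poly}
If $f$ is a non-constant regular function on $G^c$, then for every $C>0$
$$\kappa^n\{g\in G\,|\,|f(g)|\leq C\}\longrightarrow0.$$
\end{lemma}
\begin{proof}
The two-sided translates of $f$ span a finite-dimensional space $V$. Let $e_g\in V^*$ be evaluation at $g$. The space $V$ contains the matrix coefficients of a non-trivial representation of the simple group $G$. Hence $\|e_g\|\to\infty$ as $g\to\infty$.

Applying $e\in V^*$ to the translate $x\mapsto f(sxs')$ gives an analytic function $F_e(s,s')$ on $G\times G$. This function is non-zero if $e\neq0$, so its zero set has measure zero. By compactness of the unit sphere of $V^*$, the measure $(\kappa\otimes\kappa)\{|F_e|\leq t\|e\|\}$ tends to zero with $t$, uniformly in $e\neq0$. Consequently
$$p(g)=(\kappa\otimes\kappa)\{(s,s')\,|\,|f(sgs')|\leq C\}$$
tends to zero as $g\to\infty$. The measure in the lemma equals $\int p\,d\kappa^{n-2}$. It tends to zero because $\kappa^n$ escapes from every compact set.
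\end{proof}

A regular function which is left $L^c$-invariant and right $H^c$-invariant is bounded on $\Gamma B_2H$. By Theorem \ref{thm:return} and Lemma \ref{lem:poly}, it is constant. Invariants of a reductive group separate closed orbits, so there is only one closed $(L^c,H^c)$-double coset in $G^c$. By Luna's theorem \cite{luna}, the union of the closed double cosets of two reductive subgroups is dense. Hence $G^c=L^cH^c$, and $\fg=\fh+\fl$. \hfill$\square$

\section{Comparison with known results}
Kobayashi conjectured in 1990 that $SL(n,\mathbb{R})/SL(m,\mathbb{R})$ has no compact form for $n>m\geq2$. After partial results, including \cite{kob-d,z,lz,ben,sh}, the conjecture was proved recently.

\begin{theorem}[\cite{kmt,kt}]
For $n>m\geq2$ and $\mathbb{K}=\mathbb{R},\mathbb{C},\mathbb{H}$, the space $SL(n,\mathbb{K})/SL(m,\mathbb{K})$ admits no compact Clifford-Klein form.
\end{theorem}

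The proof uses the homotopy theory of sphere bundles and, in two cases, the sharpness theorem. Both arguments need compactness. Theorem \ref{thm:regular} gives the stronger conclusion below, by a single argument for all cases. The ergodic and spectral methods of \cite{z,lz,mar,sh} may extend to finite volume in their own ranges, and we claim no priority there.

\begin{corollary}
None of the following spaces admits a Clifford-Klein form of finite volume.
\begin{center}
{\footnotesize
\begin{tabular}{|c|c|c|}
\hline
$G$ & $H$ & Conditions\\
\hline
$SL(n,\mathbb{K})$ & $SL(m_1,\mathbb{K})\times\dots\times SL(m_k,\mathbb{K})$ & $k\geq1$, $2\leq m_i<n$, $\sum m_i\leq n$, $\mathbb{K}=\mathbb{R},\mathbb{C},\mathbb{H}$\\
\hline
$Sp(2n,\mathbb{K})$ & $Sp(2m,\mathbb{K})$ & $n>m\geq1$, $\mathbb{K}=\mathbb{R},\mathbb{C}$\\
\hline
$SO(p+q,\mathbb{C})$ & $SO(p,\mathbb{C})$ & $p\geq2$, $q\geq1$, $pq$ even, $p+q\neq4$\\
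\hline
$SO^*(2p+2q)$ & $SO^*(2p)$ & $p\geq2$, $q\geq1$, $pq$ even\\
\hline
any simple $G$ &\begin{tabular}{c}connected derived group of a\\ Levi factor of a proper parabolic\end{tabular}
& $H$ non-compact\\
\hline
\end{tabular}}
\end{center}
\end{corollary}
\begin{proof}
In each row, $\fa_h$ and a split abelian subalgebra of the centralizer of $\fh$ span a maximal abelian subspace of $\fp$. So $\fh$ is regular.
\end{proof}

Theorem \ref{thm:compare} applies to symmetric spaces, most of which are not regular. For the corresponding compact statements see \cite{kob-d,kmt}.

\begin{corollary}
Assume that $\fg$ is simple. There is no Clifford-Klein form of finite volume if $(\fg,\fh)$ is one of the following pairs:
\begin{enumerate}
\item $(\mathfrak{so}(p+p',q+q'),\ \mathfrak{so}(p,q)+\mathfrak{so}(p',q'))$ with $p,q,p',q'\geq1$, or its complex or quaternionic Hermitian analogue;
\item $(\mathfrak{so}(p+q,\mathbb{C}),\ \mathfrak{so}(p,\mathbb{C})+\mathfrak{so}(q,\mathbb{C}))$ with $p,q\geq2$;
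\item $(\mathfrak{so}^*(2p+2q),\ \mathfrak{so}^*(2p)+\mathfrak{so}^*(2q))$ with $p,q\geq2$.
\end{enumerate}
\end{corollary}
\begin{proof}
In 1), assume $p+p'\geq q+q'$ and put $s=\min(p,q)+\min(p',q')$. Take for $\fh'$ the algebra of the same type and of signature $(p+p',s)$. Note that $p+p'-s$ is at least $|p-q|$ and at least $|p'-q'|$. In 2) and 3), the subalgebra $\fh$ is regular if $pq$ is even. If $pq$ is odd, take $\fh'=\mathfrak{so}(p+q-1,\mathbb{C})$, respectively $\fh'=\mathfrak{so}^*(2p+2q-2)$.

After conjugation, $\fa_h=\fa_{h'}$. Let $e_i$ and $f_j$ be the standard coordinates on the parts of $\fa_h$ which belong to the two factors of $\fh$. Every restricted root of $\fh$ is a root of $\fh'$ with at least the same multiplicity. In addition, $\fh'$ has the roots $\pm e_i\pm f_j$, which have no common zero except the origin. Hence $r_H<r_{H'}$ on $\fa_h\setminus\{0\}$, and Theorem \ref{thm:compare} applies.
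\end{proof}

Finally, for compact standard forms the conclusion of Theorem \ref{thm:standard} was proved in \cite{bt1,bt2} under additional hypotheses on $(\fg,\fh,\fl)$. According to \cite{bt2}, it was announced by Mehdi and Olbrich for absolutely simple $\fg$. Theorem \ref{thm:standard} shows that allowing finite volume adds no new standard triple.

\end{document}
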